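\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,mathtools,enumitem}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\ca}{\mathfrak{a}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{remarks}{Remarks}

\title{Iterated integrals and linear independence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that Manin's multiple $L$-values of weight $2$ cusp forms for $\G_0(576)$ span rational vector spaces whose dimension grows exponentially with the depth. In particular, no system of relations expresses them as polynomials of subexponential degree in finitely many periods. For arbitrary cusp forms of even weight with algebraic coefficients, we allow one weakly holomorphic form in the outermost integral and show that the dimension is at least the fourth root of the trivial upper bound, up to a polynomial factor. Both results are unconditional. They follow from a linear independence criterion for moments of solutions of regular singular differential equations.
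\end{abstract}
\maketitle

\section{Introduction and statement of results}
Iterated integrals of cusp forms, introduced by Manin \cite{M2}, provide a modular analogue of multiple zeta values. Their values satisfy many relations (see e.g.\ \cite{Br,CI}). In particular, Bringmann and Diamantis \cite{BD} used their cocycles of higher depth to write linear combinations of multiple $L$-values in terms of products of values of lower depth. It is natural to ask how far such reductions can go. In depth $1$, Manin's Periods Theorem \cite{M1} reduces all critical values of an eigenform to two numbers. In this paper, we show that in higher depth exponentially many values survive all linear relations, known or unknown. We state the results here for $\G_0(N)$, and treat general subgroups of finite index in Section \ref{general}.

We begin with weight $2$. Let $f_1,\dots,f_r\in S_2(\G_0(N))$, and denote the $n$-th Fourier coefficient of $f_j$ by $c_j(n)$. The \emph{multiple $L$-series of depth $r$}
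$$
L_{f_1,\dots,f_r}(s_1,\dots,s_r):=\sum_{n_1,\dots,n_r\ge1}\frac{c_1(n_1)\cdots c_r(n_r)}{(n_1+\dots+n_r)^{s_1}\cdots(n_{r-1}+n_r)^{s_{r-1}}n_r^{s_r}}
$$
is continued analytically by its integral representation \cite[Proposition 3.1]{BD}, which gives
\begin{equation}\label{Lvalue}
L_{f_1,\dots,f_r}(1,\dots,1)=(-2\pi i)^r\int_0^{i\infty}\int_{z_1}^{i\infty}\dots\int_{z_{r-1}}^{i\infty}\prod_{j=1}^rf_j(z_j)\,dz_r\dots dz_1.
\end{equation}
Let $\mathcal V_n(N)$ be the $\Q$-span of the numbers \eqref{Lvalue}, where $r\le n$ and the $f_j$ have rational Fourier coefficients. Its dimension is clearly at most exponential in $n$. Our first result, proved in Section \ref{wt2}, is a lower bound of the same type.

\begin{theorem}\label{main1}
If $576\mid N$, then, as $n\to\infty$,
$$
\dim_\Q\mathcal V_n(N)\gg 2^{\frac n{12}}n^{-\frac32}.
$$
\end{theorem}

The forms we use are explicit products of the Dedekind eta function and of theta functions. The theorem limits every possible reduction to lower depth.

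\begin{corollary}\label{cor}
Suppose that $576\mid N$.
\begin{enumerate}[leftmargin=*,label=\rm(\arabic*)]
\item We have $\dim_\Q(\mathcal V_n(N)/\mathcal V_{n-1}(N))\gg2^{\frac n{12}}n^{-\frac32}$ for infinitely many $n$.
\item For each finite set $S\subset\C$ there exists $\varepsilon>0$ such that, for all large $n$, some value \eqref{Lvalue} in $\mathcal V_n(N)$ is not a polynomial over $\Q$ of degree at most $e^{\varepsilon n}$ in the elements of $S$.
\end{enumerate}
\end{corollary}

For instance, $S$ may be a basis of the values of depth at most $r$, for any fixed $r$.

We next consider arbitrary forms and weights. Manin's \emph{iterated Mellin transform} is
$$
M(g_0,\dots,g_r;s_0,\dots,s_r):=(-1)^{r+1}\int_0^{i\infty}\int_{z_0}^{i\infty}\dots\int_{z_{r-1}}^{i\infty}\prod_{j=0}^rg_j(z_j)z_j^{s_j}\,dz_r\dots dz_0.
$$
We call such a value \emph{critical} if each $s_j$ is an integer with $0\le s_j\le\operatorname{wt}(g_j)-2$. Let $N$ be odd and let $\lambda$ be the modular lambda function. For $\kappa\in2\N$, let $\mathcal F_\kappa$ consist of the functions $\sqrt\lambda(1-\lambda)G$, where $G$ is a weakly holomorphic modular form of weight $\kappa$ for $\G_0(N)\cap\G(2)$ with rational coefficients, whose poles lie at cusps at which $\lambda=\infty$. The elements of $\mathcal F_\kappa$ have level $4N$ and decay exponentially at $0$ and $i\infty$.

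\begin{theorem}\label{main2}
Let $N$ be odd, and let $f_1,\dots,f_g$ be linearly independent cusp forms for $\G_0(N)$ with rational coefficients, of even weights $k_1,\dots,k_g\le k$. Assume that $\ell:=\sum_j(k_j-1)\ge2$. Let $\mathcal W_n$ be the $\Q$-span of the critical values $M(F,f_{j_1},\dots,f_{j_r};s_0,\dots,s_r)$ with $r\le n$, $F\in\mathcal F_\kappa$, and $\kappa\le(k-2)n+2$. Then, as $n\to\infty$,
$$
\ell^{\frac n4}n^{-4}\ll\dim_\Q\mathcal W_n\ll\ell^nn^4.
$$
\end{theorem}

For example, for the single form $\Delta$ we have $\ell=11$. The assumptions on the level and on the rationality of the coefficients are relaxed in Theorem \ref{main3}.

Relations among weight $2$ periods of depth $1$ are governed by the analytic subgroup theorem (see \cite{HW}), which does not cover iterated integrals in general. Linear independence of iterated integrals \emph{as functions} is well understood \cite{DDMS,Mat}. For their values at cusps, we are not aware of an earlier lower bound that grows faster than every polynomial in the depth. The closest results in spirit are the logarithmic lower bounds of Ball--Rivoal \cite{BR} for odd zeta values and of Fischler--Rivoal \cite{FR} for values of $G$-functions, and Fischler's improvement \cite{F2} of the former. As in \cite{F1,F2}, we follow the method of Siegel and Shidlovsky. Our zero estimate uses a Wronskian and Fuchs' relation in the manner of Chudnovsky and of Bertrand--Beukers \cite{BB}, and the use of moments is related to the Hankel determinants of \cite{Zu}. Two features of our argument are the following:
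\begin{enumerate}[leftmargin=*]
\item We integrate products of two functions. The first is made very small along the whole path, and the second ranges over a full space of solutions. Starting from $m$ functions, this gives about $\sqrt m$ independent numbers (Theorem \ref{crit}).
\item Such integrals normally involve quasi-periods, which is the reason for the form $F$ in Theorem \ref{main2}. To avoid them in Theorem \ref{main1}, we only use words in three cusp forms along which the accumulated character stays in a region where all cohomology is holomorphic.
\end{enumerate}
The method does not prove the irrationality of any specified value, and it gives independence over a fixed number field but not over $\overline\Q$. We do not expect the exponents to be optimal.

In Section \ref{prel}, we fix notation and prove the independence of the functions that we integrate. Section \ref{moments} contains the criterion. We apply it to weight $2$ in Section \ref{wt2} and to general weights in Section \ref{general}.

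\section{Preliminaries}\label{prel}
Throughout, $K\subset\C$ is a number field.

\subsection{The modular lambda function}
Let $\theta_2,\theta_3,\theta_4$ be the Jacobi theta constants with nome $e^{\pi i\tau}$, so that $\theta_3^4=\theta_2^4+\theta_4^4$ and $\theta_2\theta_3\theta_4=2\eta^3$. The function $x=\lambda(\tau):=\theta_2^4/\theta_3^4$ is the universal covering $\HH\to\C\setminus\{0,1\}$, with group $\G(2)/\{\pm1\}$. It sends the cusps $i\infty,0,1$ to $0,1,\infty$ and the imaginary axis onto $(0,1)$. In this way we view functions on $\HH$ as functions of $x\in(0,1)$. Fractional powers of $x$ and $1-x$ are positive on this interval. We set
\begin{equation}\label{partial}
\partial:=x(1-x)\frac d{dx}=\frac1{\pi i\theta_3^4}\frac d{d\tau},\qquad u:=\theta_3^2,\qquad v:=\tau\theta_3^2.
\end{equation}
The functions $u$ and $v$ solve the hypergeometric equation
\begin{equation}\label{hyp}
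\partial^2u=\tfrac14x(1-x)u,
\end{equation}
and $\delta:=u\partial v-v\partial u$ equals $\frac1{\pi i}$. On $(0,1)$, the functions $u,v,\partial u,\partial v$ grow at most logarithmically.

\subsection{Regular singular systems}
We consider systems $\partial h=Ah$, where $A$ is a square matrix of polynomials. Their singularities lie in $\{0,1,\infty\}$. A system is \emph{regular singular} if its solutions have moderate growth in sectors at these points. We use the following standard facts (see \cite[Chapters 3 and 5]{PS}). The property is preserved by duals, tensor products, and automorphisms of $\C$. A block triangular system has it if its diagonal blocks do. Formal Laurent series solutions of a regular singular system converge, and its monodromy group is Zariski dense in its differential Galois group.

\subsection{Iterated integrals}\label{itint}
Let $\G\subset\G(2)$ have finite index, and let $f_1,\dots,f_g$ be linearly independent cusp forms for $\G$ of even weights $k_1,\dots,k_g$. A \emph{letter} is a pair $\ca=(j,s)$ with $0\le s\le k_j-2$, and we write $|w|$ for the length of a word $w$. Set $J_\emptyset:=1$ and
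$$
J_{\ca w}(\tau):=-\pi i\int_\tau^{i\infty}f_j(z)z^sJ_w(z)\,dz.
$$
These functions are bounded on the imaginary axis, and
\begin{equation}\label{dJ}
\partial J_{\ca w}=\omega_\ca J_w,\qquad\text{where }\ \omega_\ca:=\frac{f_j}{u^{k_j}}\,u^{k_j-2-s}v^s.
\end{equation}
Moreover, $J_wJ_{w'}$ is the sum of $J_{w''}$ over the shuffles $w''$ of $w$ and $w'$.

Let $\mathbb F_0$ be the field of modular functions for a normal subgroup of finite index of $\G(2)$ contained in $\G$, and let $\mathbb F:=\mathbb F_0(u,v,\partial u,\partial v)$. Part (2) of the next lemma follows the argument of \cite{DDMS}; compare \cite{Mat} for level $1$.

\begin{lemma}\label{indep}\hspace{0cm}
\begin{enumerate}[leftmargin=*,label=\rm(\arabic*)]
\item The monomials of a fixed degree in $u,v,\partial u,\partial v$ are linearly independent over $\mathbb F_0$.
\item The functions $J_w$ are linearly independent over $\mathbb F$.
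\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $\G$ is normal in $\G(2)$, with function field $\mathbb F_0$.

(1) The substitution $\tau\mapsto\g\tau$ multiplies the invertible matrix $U:=\begin{psmallmatrix}v&u\\\partial v&\partial u\end{psmallmatrix}$ on the right by $\pm\g^T$. Since $\G$ is Zariski dense in $\SL_2(\C)$, a homogeneous relation specialises, at a general point $\tau$, to a homogeneous polynomial vanishing on $U(\tau)\SL_2(\C)$. Such a polynomial is zero.

(2) Suppose that $\sum_wc_wJ_w=0$ is a non-trivial relation. Choose it so that the largest length $n$ occurring is minimal, and then so that the number of words of length $n$ occurring is minimal. We may assume that $c_{w_0}=1$ for a word $w_0$ of length $n\ge1$. Applying $\partial$ gives a smaller relation, and so $\partial c_w+\sum_\ca c_{\ca w}\omega_\ca=0$ for all $w$. Hence $c_w$ is constant if $|w|=n$. Taking for $w$ the word $w_0$ without its first letter, we see that a non-trivial $\C$-linear combination $G$ of the $J_\ca$ lies in $\mathbb F$.

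Now $\mathbb F/\C(x)$ is the Picard--Vessiot extension of a regular singular equation, and the identity component of its Galois group is $\SL_2$. Since $\partial G$ satisfies a linear differential equation over $\C(x)$, so does $G$. Thus $G$ lies in a finite-dimensional algebraic representation of that group \cite[Corollary 1.38]{PS}. Therefore the $\G$-module generated by $1$ and $G$ is completely reducible. A complement to $\C$ in it is mapped injectively by $d$ into $\bigoplus_jf_j\C_{k_j-2}[\tau]d\tau$, where $\C_{k-2}[\tau]$ denotes the polynomials of degree at most $k-2$. Its image contains an irreducible submodule, which has the form $f\C_{k-2}[\tau]d\tau$ with $0\ne f\in S_k(\G)$. So the forms $fP\,d\tau$ have primitives that depend linearly and $\G$-equivariantly on $P$. This says that the period cocycle of $f$ is a coboundary, which contradicts the Eichler--Shimura isomorphism \cite[Theorem 8.4]{Sh}.
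\end{proof}

\section{Moments and linear independence}\label{moments}
We call a column vector $h$ of functions on $(0,1)$ \emph{admissible} if $h=O((x(1-x))^{\varepsilon-1})$ for some $\varepsilon>0$ and $h$ solves a given regular singular system $\partial h=Ah$, with $A$ a matrix over $K[x]$. We let $W(h)\subset\C$ be the $K$-span of the entries of the \emph{moments} $\int_0^1x^ah\,dx$, $a\in\N_0$. If $y$ is admissible and bounded, then so is $yy^T$, viewed as a solution of the tensor square of the system. The aim of this section is the following criterion.

\begin{theorem}\label{crit}
Let $y=(y_1,\dots,y_m)^T$ be admissible and bounded, with entries that are linearly independent over $\C(x)$, and set $W:=W(yy^T)$. Let $\mu,D\in\N$ and $t\ge1$, and assume the following.
\begin{enumerate}[leftmargin=*,label=\rm(\arabic*)]
\item The local monodromies $T_0,T_1,T_\infty$ of the system for $y$ satisfy $(T^\mu-1)^D=0$.
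\item No two eigenvalues of $T_\infty$, distinct or not, have product $1$.
\item For some $K$-basis of $W$, there are positive integers $q_a\ll e^{ta}$ such that the coordinates of $q_a\int_0^1x^by_iy_j\,dx$ are algebraic integers for all $b\le a$ and all $i,j$.
\end{enumerate}
Then
$$
\dim_KW\ge\frac{1}{35\mu[K:\Q]t}\sqrt{\frac mD}.
$$
\end{theorem}

\subsection{Generating series}
For $h$ admissible and $\varphi\in\Hom_K(W(h),\C)$, we set
$$
\Phi^\varphi(x):=\sum_{a\ge0}\varphi\left(\int_0^1z^ah(z)\,dz\right)x^{-a-1},
$$
where $\varphi$ is applied to each entry.

\begin{lemma}\label{series}
We have $\partial\Phi^\varphi=A\Phi^\varphi+B^\varphi$, where $B^\varphi$ is a vector of polynomials of degree less than $\max(1,\deg A)$ that depends linearly on $\varphi$. The series $\Phi^\varphi$ converges for $|x|>1$. If $h$ has $m$ entries and $1$ is not an eigenvalue of $T_\infty$, then $\dim_KW(h)\le m\max(1,\deg A)$.
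\end{lemma}
\begin{proof}
For $a\ge0$, the coefficient of $x^{-a-1}$ in $A\Phi^\varphi-\partial\Phi^\varphi$ is the image under $\varphi$ of
$$
\int_0^1z^a\big(a+1-(a+2)z+A(z)\big)h(z)\,dz=\big[z^{a+1}(1-z)h(z)\big]_0^1=0.
$$
This gives the first claim. The vector obtained by appending $1$ to $\Phi^\varphi$ therefore solves a block triangular regular singular system, which gives the convergence. If $B^\varphi=0$, then $\Phi^\varphi$ is a solution of the original system that is single-valued at $\infty$. Under the last assumption it vanishes, and so does $\varphi$. Hence $\varphi\mapsto B^\varphi$ is injective.
\end{proof}

If $\varphi$ takes values in $K$, then we may apply any embedding of $K$ to the differential equation for $\Phi^\varphi$. The conjugate series again converges for $|x|>1$. Thus
\begin{equation}\label{house}
\text{all conjugates of the entries of }\ \varphi\left(\int_0^1x^ah\,dx\right)\ \text{ are }\ O(2^a).
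\end{equation}

In the next two subsections we work under the assumptions of Theorem \ref{crit}, with $h=yy^T$. By (2) and Lemma \ref{series}, $W$ is finite-dimensional. We write $\iota\in\Hom_K(W,\C)$ for the inclusion. Implied constants may depend on $y$.

\subsection{A zero estimate}
The point of the next result is its uniformity in $\varphi$.

\begin{proposition}\label{zero}
There are a neighbourhood $\mathcal U$ of $\iota$ in $\Hom_K(W,\C)$ and $b_0\in\N$ with the following property. If $\varphi\in\mathcal U$, and $P\in K[x]^m$ is a row vector of degree at most $a$ such that
\begin{equation}\label{vanish}
\varphi\left(\int_0^1x^b(Py)y_j\,dx\right)=0\qquad\text{for }0\le b<a+b_0\text{ and }1\le j\le m,
\end{equation}
then $P=0$.
\end{proposition}
\begin{proof}
Let $Y$ be a fundamental matrix of $\partial y=Ay$ on the upper half of the $x$-plane, and write $y=Y\mathbf c$ on $(0,1)$, with $\mathbf c\in\C^m$. Continuation along a loop $\g$ based at $2i$ sends $Y$ to $YM_\g$. The vectors $M_\g\mathbf c$ span $\C^m$. Indeed, if their span $V$ were proper, then the subspace $Y(x)V$ would be single-valued. Its Pl\"ucker coordinates would have moderate growth, so it would depend rationally on $x$. This would give a linear relation over $\C(x)$ among the $y_j$.

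We view $\Phi=\Phi^\varphi$ as an $m\times m$ matrix, so that $\partial\Phi=A\Phi+\Phi A^T+B$. Set $Z:=Y^{-T}$ and
$$
\mathbb Y:=\begin{pmatrix}Y&\Phi Z\\0&Z\end{pmatrix},\qquad\text{so that}\qquad\partial\mathbb Y=\begin{pmatrix}A&B\\0&-A^T\end{pmatrix}\mathbb Y.
$$
This system is regular singular, and its monodromy has the form
$$
\rho(\g)=\begin{pmatrix}M_\g&C_\g^\varphi\\0&M_\g^{-T}\end{pmatrix},
$$
with $C^\varphi_\g$ linear in $\varphi$. We claim that, for $\varphi$ near $\iota$, the algebra $\mathfrak A$ spanned by the $\rho(\g)$ contains all matrices $\begin{psmallmatrix}0&X\\0&0\end{psmallmatrix}$.

Since $\Phi$ is single-valued on $|x|>1$, the circle $|x|=2$ has block diagonal monodromy. By (2), its two blocks have no common eigenvalue. Hence the projections onto the two blocks lie in $\mathfrak A$. It follows that $\mathfrak A$ contains $\begin{psmallmatrix}0&X\\0&0\end{psmallmatrix}$ for
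\begin{equation}\label{X}
X=M_{\g'}C_\g^\varphi M_{\g''}^{-T},
\end{equation}
where $\g,\g',\g''$ are arbitrary loops. Now
$$
\Phi^\iota(x)=\int_0^1\frac{y(z)y(z)^T}{x-z}\,dz.
$$
Let $\g$ go down through $(1,\infty)$ and come back up through $(0,1)$. By the Plemelj formula, continuation along $\g$ adds $2\pi iY\mathbf c\mathbf c^TY^T$ to $\Phi^\iota$. Thus $C_\g^\iota=2\pi i\mathbf c\mathbf c^TM_\g^{-T}$, and for $\varphi=\iota$ the matrices \eqref{X} include all $2\pi i(M_{\g'}\mathbf c)(M_{\g''}^{-1}M_\g^{-1}\mathbf c)^T$. These span the space of $m\times m$ matrices. A basis chosen among them remains a basis for $\varphi$ in a neighbourhood $\mathcal U$ of $\iota$, and the claim follows.

Now let $\varphi\in\mathcal U$, and suppose that $P\ne0$ satisfies \eqref{vanish}. If $Q$ is the polynomial part of $P\Phi$, then \eqref{vanish} gives $P\Phi-Q=O(x^{-a-b_0})$ at $\infty$. Consider the row vector of functions
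$$
(P,-Q)\mathbb Y=\big(PY,\,(P\Phi-Q)Z\big).
$$
The $\C$-span $\mathcal S$ of its entries is stable under monodromy, and the space $\mathcal K\subset\C^m\oplus\C^m$ of linear relations among its entries is stable under $\mathfrak A$. If $\mathcal K$ contained a vector with non-zero second component, then by the claim it would contain $\C^m\oplus0$, which is impossible because $PY\ne0$. Therefore $\mathcal S$ has a basis consisting of all $m$ entries of $(P\Phi-Q)Z$ and of at most $m$ entries of $PY$.

Let $\mathfrak w\ne0$ be the Wronskian of this basis. By (1), continuation around $0$ or $1$ multiplies $\mathfrak w$ by a root of unity, so a power of $\mathfrak w$ is single-valued. Since $\mathbb Y$ is an affine function of $\varphi$, and $\varphi$ ranges over a finite-dimensional space, the exponents in the moderate growth of $\mathbb Y$ are bounded independently of $\varphi$. Hence there exists $C\in\N$, depending only on $y$, such that $(x(1-x))^C\mathfrak w$ is bounded near $0$ and $1$, and
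$$
\mathfrak w=O\left(|x|^{ma-m(a+b_0)+C}\right)\qquad\text{as }x\to\infty.
$$
Here the implied constant may depend on $P$ and $\varphi$. If $b_0>3C$, then a power of $(x(1-x))^C\mathfrak w$ is entire and tends to zero at $\infty$. This contradicts $\mathfrak w\ne0$.
\end{proof}

\subsection{Small functions and the proof of the criterion}
Set $\varrho:=(\frac23)^{1/\mu}$.

\begin{lemma}\label{small}
Assume that $m\ge72D$, and let $S:=\lfloor a\sqrt{m/(8D)}\rfloor$. For all large $a$, there exists a non-zero $P\in\Z[x]^m$ of degree less than $a$, with coefficients of absolute value at most $2^a$, such that
$$
\int_0^1x^b(Py)y_j\,dx\ll4^a\varrho^S\qquad\text{uniformly in }a,\ b\ge0,\text{ and }j.
$$
\end{lemma}
\begin{proof}
By (1), each $y_j$ is a polynomial of degree less than $D$ in $\log x$, whose coefficients are Laurent series in $x^{1/\mu}$ converging for $0<|x|<1$. No negative powers occur because $y_j$ is bounded. The same holds with $1-x$ in place of $x$.

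Let $P$ have degree less than $a$ and coefficients in $\{0,1,\dots,2^a\}$. There are more than $2^{ma^2}$ choices. At $0$ we write $Py=\sum_{l<D}G_l(z)(\log x)^l$ with $z=(\frac43x)^{1/\mu}$, and at $1$ we do the same with $1-x$. This gives $2D$ functions that are holomorphic on $|z|\le1$. In both cases $|x|\le\frac74$ on this disc. So, for large $a$, these functions and their Taylor coefficients are bounded by $4^a$.

The real and imaginary parts of the first $S$ Taylor coefficients of these functions form a point of $[-4^a,4^a]^{4DS}$. We divide this cube into cubes of side $2^{-S}$. Since $S\ge2a+1$, their number is at most $2^{8DS^2}\le2^{ma^2}$. Hence two choices of $P$ give points in the same small cube, and we take their difference. For it, the first $S$ Taylor coefficients are at most $2^{1-S}$ in absolute value, and the others are at most $2\cdot4^a$. On each half of $(0,1)$ the relevant variable satisfies $0<z\le\varrho$, and $\varrho>\frac12$. Therefore
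$$
Py\ll4^a\varrho^S|\log(x(1-x))|^D\qquad\text{on }(0,1),
$$
and the claim follows by integration.
\end{proof}

\noindent{\it Proof of Theorem \ref{crit}.}
Let $\xi=(\xi_1,\dots,\xi_d)$ be the basis in (3). We have $d\ge1$, because the moments of $y_1^2$ do not all vanish. So we may assume that $m\ge72D$. Let $a$ be large, take $P$ from Lemma \ref{small} and $b_0$ from Proposition \ref{zero}, and write
$$
q_{2a+b_0}\int_0^1x^b(Py)y_j\,dx=\Lambda_{b,j}(\xi)\qquad(0\le b<a+b_0,\ 1\le j\le m).
$$
By (3), the linear forms $\Lambda_{b,j}$ have coefficients in the ring of integers of $K$. By \eqref{house}, all conjugates of these coefficients are $O(a8^ae^{2ta})$, hence at most $H:=e^{5ta}$. Moreover, $\Lambda_{b,j}(\xi)\ll H\varrho^S$.

Let $d'\le d$ be the rank of this system of forms. Choose a non-zero minor $\Delta$ of size $d'$ (with $\Delta=1$ if $d'=0$). Its norm is a non-zero integer, so $|\Delta|\gg H^{-d'([K:\Q]-1)}$. By Cramer's rule, there is a vector $\xi'\in\C^d$, supported on the columns of this minor, at which the $d'$ chosen forms take the same values as at $\xi$, and
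$$
|\xi'|\ll\frac{H^{d'-1}\cdot H\varrho^S}{|\Delta|}\ll H^{d[K:\Q]}\varrho^S.
$$
All the forms $\Lambda_{b,j}$ vanish at $\xi-\xi'$. In other words, the $K$-linear map $\varphi$ with $\varphi(\xi_\nu)=\xi_\nu-\xi'_\nu$ satisfies \eqref{vanish}. Since $P\ne0$, Proposition \ref{zero} shows that $\varphi\notin\mathcal U$, so $\xi'$ does not tend to zero as $a\to\infty$. Consequently
$$
5td[K:\Q]\ge\frac{\log\frac32}\mu\sqrt{\frac m{8D}}.
$$
As $5\sqrt8<35\log\frac32$, this proves the theorem.\qed

\subsection{Denominators}
We now give a way to verify condition (3). Fix a number field $K'\supset K$ and $C,\mu\in\N$, and set $\Delta_i:=C^i\operatorname{lcm}(1,\dots,i)$. We say that a series
$$
\sum_{i,l}c_{i,l}\,x^{-\frac i\mu}(\log x)^l\in K'\big(\big(x^{-\frac1\mu}\big)\big)[\log x]
$$
has \emph{type} $s\in\N_0$ if, for some $c\in\N$, it only involves $i>-c$ and all $c\Delta_{i+c}^sc_{i,l}$ are algebraic integers. The series of type $s$ form a $K'$-vector space, and types add under multiplication. Elements of $K'[x,\frac1{x(1-x)}]$ have type $0$. By Eisenstein's theorem, any finitely many branches of algebraic functions over $K(x)$ have type $1$, for suitable $K'$, $C$, and $\mu$. Finally, suppose that $x\frac{d}{dx}\Xi$ has type $s$ and degree at most $l$ in $\log x$. Then $\Xi$ has type $s+l+1$, because termwise integration introduces only a denominator $i^{l+1}$ in the terms with index $i\neq0$.

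\begin{lemma}\label{denom}
Let $h$ be admissible. Assume that its system is block lower triangular with at most $n+1$ diagonal blocks. Assume also that each diagonal block has a fundamental matrix $Y_r$ at $\infty$ such that the entries of $Y_r$ and $Y_r^{-1}$ have type $s$ and degree at most $s$ in $\log x$. If all $y_iy_j$ are $K[x]$-linear combinations of entries of $h$, then condition {\rm(3)} of Theorem \ref{crit} holds with
$$
t=\mu(2+\log C)(n+1)(3s+1).
$$
\end{lemma}
\begin{proof}
Extend a coordinate functional on $W\subset W(h)$ to a $K$-linear map $\varphi:W(h)\to K$. Let $\Phi_0,\dots,\Phi_n$ be the blocks of the series $\Phi^\varphi$ attached to $h$. By Lemma \ref{series}, we have $\partial(Y_r^{-1}\Phi_r)=Y_r^{-1}G_r$, where the entries of $G_r$ are $K[x]$-linear combinations of $1$ and of the entries of $\Phi_0,\dots,\Phi_{r-1}$. They contain no logarithms. If they have type $s'$, then $Y_r^{-1}\Phi_r$ has type $s'+2s+1$ and $\Phi_r$ has type $s'+3s+1$. By induction, $\Phi^\varphi$ has type $(n+1)(3s+1)$. The claim follows since there are finitely many coordinate functionals and $\log\Delta_i\le(2+\log C)i$.
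\end{proof}

\section{The case of weight $2$}\label{wt2}
In this section we prove Theorem \ref{main1} and Corollary \ref{cor}. We take $K=\Q$.

\subsection{A family of cusp forms}
For $p=(a,b)\in\Q^2$, set
$$
e_p:=\left(\frac x{16}\right)^{\frac a{12}}(1-x)^{\frac b{12}},\qquad\Theta_p:=e_p\theta_3^4.
$$
Let $\mathcal P$ be the set of $(a,b)\in\N^2$ with $a+b<12$ and $a\equiv b\pmod3$.

\begin{lemma}\label{level}
If $p\in\mathcal P$, then $\Theta_p(24\tau)$ belongs to $S_2(\G_0(576))$ and has integral Fourier coefficients.
\end{lemma}
\begin{proof}
Put $c:=12-a-b$. Then $(a,b,c)=(j+3a',j+3b',j+3c')$ with $j\in\{1,2,3\}$ and $a',b',c'\in\N_0$, and $j+a'+b'+c'=4$. We have
$$
\Theta_p=\left(\tfrac12\theta_2\right)^{\frac a3}\theta_4^{\frac b3}\theta_3^{\frac c3}=\eta^j\left(\tfrac12\theta_2\right)^{a'}\theta_4^{b'}\theta_3^{c'}.
$$
With $\theta(\tau):=\sum_{n\in\Z}e^{2\pi in^2\tau}$, we have
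$$
\theta_2(24\tau)=\theta(3\tau)-\theta(12\tau),\qquad\theta_3(24\tau)=\theta(12\tau),\qquad\theta_4(24\tau)=2\theta(48\tau)-\theta(12\tau).
$$
These three functions and the cusp form $\eta(24\tau)$ have weight $\frac12$ for $\G_0(576)$ and character $(\frac{12}\cdot)$ (see \cite{SS}). A product of four of them has weight $2$ and trivial character.
\end{proof}

We apply the notation of Subsection \ref{itint} to the three forms
$$
\Theta_{(10,1)}=\tfrac18\eta\theta_2^3,\qquad\Theta_{(1,10)}=\eta\theta_4^3,\qquad\Theta_{(1,1)}=\eta\theta_3^3,
$$
which are linearly independent cusp forms for the subgroup of $\G(2)$ fixing $x^{1/24}$ and $(1-x)^{1/24}$. We call the corresponding letters $1,2,3$. Then
\begin{equation}\label{letters}
\omega_1=\frac x{16}\,e_{(-2,1)},\qquad\omega_2=(1-x)\,e_{(1,-2)},\qquad\omega_3=e_{(1,1)}.
\end{equation}
Accordingly, we set $\chi(1):=(-2,1)$, $\chi(2):=(1,-2)$, $\chi(3):=(1,1)$, and extend $\chi$ additively to words. The key point is that these three vectors are short and have sum zero.

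\subsection{Confined words}
Let $\mathcal D_n$ be the set of all suffixes of words obtained by concatenating $n$ blocks, each equal to $123$ or $213$. It has at least $2^n$ elements, and
$$
\chi(w)\in\Sigma:=\{(0,0),(1,1),(-1,2),(2,-1)\}\qquad\text{for }w\in\mathcal D_n.
$$
Let $\mathcal D'_n$ be the set of words of length at most $6n$ all of whose suffixes $w$ satisfy $\chi(w)\in\Sigma+\Sigma$. A suffix of a shuffle is a shuffle of suffixes, so $\mathcal D_n'$ contains all shuffles of two words of $\mathcal D_n$. Each $(a,b)\in\Sigma+\Sigma$ satisfies $a,b\le4$, $a+b\ge0$, and $a\equiv b\pmod 3$. Hence
\begin{equation}\label{confined}
p(w):=(5,5)-\chi(w)\in\mathcal P\qquad\text{for all }w\in\mathcal D_n'.
\end{equation}
We define vectors $y$ and $h$ by
$$
y_w:=e_{(\frac52,\frac52)-\chi(w)}J_w\quad(w\in\mathcal D_n),\qquad h_w:=e_{p(w)}J_w\quad(w\in\mathcal D_n').
$$
These functions tend to zero at $0$ and $1$, and each $y_wy_{w'}$ is a sum of entries of $h$. By \eqref{dJ} and \eqref{letters}, if $p(w)=(a,b)$, then for $i\in\N_0$
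\begin{equation}\label{dh}
\partial\left(x^ih_w\right)\in\left(i+\tfrac a{12}-\left(i+\tfrac{a+b}{12}\right)x\right)x^ih_w+\Q[x]h_{w^-}.
\end{equation}
Here $w^-$ is $w$ without its first letter, and the last term is absent if $w=\emptyset$. The analogous relation holds for $y$. In particular, $y$ and $h$ solve systems over $\Q[x]$ that are block triangular with respect to the length. The diagonal blocks have diagonal fundamental matrices whose entries are functions $e_p$, for $p$ in a finite set independent of $n$. Thus $y$ and $h$ are admissible.

\begin{lemma}\label{holom}
We have $W(h)\subset\mathcal V_{6n+1}(576)$.
\end{lemma}
\begin{proof}
Let $I(G):=\int_0^1G\frac{dx}{x(1-x)}$. Then $W(h)\subset\sum_wI(\Q[x]h_w)$, and $I$ annihilates the left-hand side of \eqref{dh}. Since $i+\frac{a+b}{12}\ne0$, induction on the length of $w$ and on the degree shows that $W(h)$ lies in the span of the numbers $I(h_w)$, $w\in\mathcal D_n'$. By \eqref{partial},
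$$
I(h_w)=-\pi i\int_0^{i\infty}\Theta_{p(w)}(\tau)J_w(\tau)\,d\tau.
$$
We rescale all variables by $24$. By \eqref{confined} and Lemma \ref{level}, the result is $12^{|w|+1}$ times a value \eqref{Lvalue} of depth $|w|+1$, attached to forms in $S_2(\G_0(576))$ with integral coefficients.
\end{proof}

\noindent{\it Proof of Theorem \ref{main1}.}
It suffices to treat $N=576$. We apply Theorem \ref{crit} to $y$, which has $m\ge2^n$ entries. They are linearly independent over $\C(x)$ by Lemma \ref{indep} (2).

The system for $y$ has $3n+1$ diagonal blocks, whose local monodromies have order dividing $24$. So condition (1) holds with $\mu=24$ and $D=3n+1$. The sum of the coordinates of an element of $\Sigma$ is $0$, $1$, or $2$. Hence, for one orientation of the loop, the eigenvalues of $T_\infty$ are among $e^{2\pi ij/12}$ with $j\in\{3,4,5\}$. This gives (2). The functions $e_p^{\pm1}$ are algebraic, so Lemma \ref{denom} applies to $h$ with $s=1$ and with $K',C$ independent of $n$. Thus (3) holds with $t\ll n$.

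Theorem \ref{crit} and Lemma \ref{holom} now give
$$
\dim_\Q\mathcal V_{6n+1}(576)\ge\dim_\Q W\left(yy^T\right)\gg2^{\frac n2}n^{-\frac32},
$$
with an absolute implied constant. Since the spaces $\mathcal V_n(576)$ increase with $n$, the theorem follows.\qed

\medskip
\noindent{\it Proof of Corollary \ref{cor}.}
If the dimensions in (1) were $o(2^{n/12}n^{-3/2})$, then so would be their partial sums, contrary to Theorem \ref{main1}. The polynomials in (2) span a space of dimension at most $(e^{\varepsilon n}+1)^{|S|}$, so any $\varepsilon>0$ with $12\varepsilon|S|<\log2$ works.\qed

\section{The case of general weight}\label{general}
Let $\G\subset\G(2)$ be any subgroup of finite index. Let $f_1,\dots,f_g$ be linearly independent cusp forms for $\G$ of even weights $k_j\le k$, with Fourier coefficients in $K$. The number of letters is $\ell=\sum_j(k_j-1)$, and we assume that $\ell\ge2$. Fix $N\in\N$ divisible by all ramification indices of $\lambda$ on the compactification of $\G\backslash\HH$, and $\alpha\in\Q\cap(0,1)$ with $N\alpha\notin\Z$.

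Let $R$ be the ring of modular functions for $\G$ with Fourier coefficients in $K$ that have poles only where $\lambda=\infty$. For $\kappa\in2\N$, set
$$
\mathcal F_\kappa:=\lambda^\alpha(1-\lambda)u^\kappa R.
$$
Let $\mathcal W_n$ be the $K$-span of the critical values $M(F,f_{j_1},\dots,f_{j_r};s_0,\dots,s_r)$ with $r\le n$, $F\in\mathcal F_\kappa$, and $\kappa\le(k-2)n+2$. Implied constants in this section may depend on the data just fixed, but not on $n$.

\begin{theorem}\label{main3}
As $n\to\infty$, we have $\ell^{\frac n4}n^{-4}\ll\dim_K\mathcal W_n\ll\ell^nn^4$.
\end{theorem}

The weight $2$ form $u^2$ vanishes only at the cusps where $\lambda=\infty$. Therefore Theorem \ref{main2} is the case $\G=\G_0(N)\cap\G(2)$, $K=\Q$, $\alpha=\frac12$.

\subsection{A module of iterated integrals}
Series with coefficients in $K$ that are linearly independent over $K(x)$ remain so over $\C(x)$. It follows that the fraction field of $R$ is finite over $K(x)$ and that $R$ is integral over $K[x]$. Hence $R$ is a free $K[x]$-module of finite rank, and a basis of it is linearly independent over $\C(x)$. The ring $R$ is stable under $\partial$ and contains the functions $f_j/u^{k_j}$.

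For even $j\ge0$, let $\mathcal A_j$ be the $R$-span of the monomials of degree $j$ in $u,v,\partial u,\partial v$. It is stable under $\partial$, by \eqref{hyp}. Let $\deg w$ be the sum of $k_i-2$ over the letters $(i,s)$ of $w$. For even $j\ge(k-2)n$, we define
$$
E(n,j):=\bigoplus_{|w|\le n}\mathcal A_{j-\deg w}\,J_w.
$$
By \eqref{dJ}, this $K[x]$-module is stable under $\partial$. By the shuffle formula, products of two of its elements lie in $E(2n,2j)$. By Lemma \ref{indep}, the products of a basis element of $R$, a monomial, and a function $J_w$ form a basis $\mathbf b(n,j)$ of it that is linearly independent over $\C(x)$. Thus
\begin{equation}\label{rank}
\ell^n\le\operatorname{rank}E(n,j)\ll\ell^n(j+1)^3.
\end{equation}
The matrix of $\partial$ in this basis has bounded degree. It is block triangular with respect to the length, with $n+1$ diagonal blocks, each of which is a direct sum of systems $\mathcal A_{j'}$ with $j'\le j$. Choose $\mu\in 2N\N$ with $\frac12\mu\alpha\in\Z$.

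\begin{lemma}\label{blocks}
The system $\mathcal A_j$ is regular singular, and its local monodromies satisfy $(T^N-1)^{j+1}=0$. For suitable $K'$ and $C$ independent of $j$, it has a fundamental matrix at $\infty$ such that its entries and those of its inverse have type $j+1$ and degree at most $j$ in $\log x$.
\end{lemma}
\begin{proof}
We have $\mathcal A_j\cong R\otimes\Sym^j(V\oplus V)$, where $V$ is the rank two system for $(u,\partial u)$. The local monodromies of $R$ have order dividing $N$, and those of $V$ are unipotent up to sign. As $j$ is even, this gives the first assertion.

The system $R$ has a fundamental matrix formed by the conjugates of its basis. Its entries and those of its inverse are algebraic over $K(x)$, so they have type $1$. With $H_i:=1+\frac12+\dots+\frac1i$, a basis of solutions of \eqref{hyp} at $\infty$ is
$$
\sum_{i\ge0}\binom{2i}i^2\frac{x^{-i-\frac12}}{16^i},\qquad\sum_{i\ge0}\binom{2i}i^2\frac{x^{-i-\frac12}}{16^i}\big(4H_{2i}-4H_i-\log x\big).
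$$
If $16\mid C$, then these series and their images under $\partial$ have type $1$. The resulting fundamental matrix of $V$ has constant determinant, so the entries of its inverse have type $1$ too. The second assertion follows by taking symmetric powers.
\end{proof}

Set $I(G):=\int_0^1Gx^{\alpha-1}dx$. For $G\in R$ and $w=(j_1,s_1)\cdots(j_r,s_r)$, equation \eqref{partial} gives
\begin{equation}\label{IM}
I\left(G\delta^lu^{\kappa-2-s_0}v^{s_0}J_w\right)=(\pi i)^{r+1-l}M(F,f_{j_1},\dots,f_{j_r};s_0,\dots,s_r),
\end{equation}
where $F=\lambda^\alpha(1-\lambda)u^\kappa G\in\mathcal F_\kappa$.

\begin{lemma}\label{reduce}
The space $I(E(n,j))$ is spanned by the numbers \eqref{IM} with $|w|\le n$, $l\ge0$, $0\le s_0\le\kappa-2$, and $2l+\kappa-2=j-\deg w$.
\end{lemma}
\begin{proof}
Put $\nabla:=\partial+\alpha-(\alpha+1)x$. For $G\in E(n,j)$, we have $I(\nabla G)=[x^\alpha(1-x)G]_0^1=0$.

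Filter $\mathcal A_{j'}$ by the degree in $\partial u,\partial v$. The operator $\nabla$ raises this degree by at most one. The part that raises it is the $R$-linear derivation sending $u,v,\partial u,\partial v$ to $\partial u,\partial v,0,0$. This is the raising operator of an action of $\mathfrak{sl}_2$ on polynomials in four variables. A graded complement to its image is the kernel of the lowering operator, which consists of the polynomials in $u$, $v$, and $\delta$. By induction on the degree, each element of $\mathcal A_{j'}$ is congruent modulo $\nabla\mathcal A_{j'}$ to an $R$-linear combination of monomials in $u,v,\delta$. Since $\nabla(GJ_{\ca w})=(\nabla G)J_{\ca w}+G\omega_\ca J_w$, the claim follows by induction on the length.
\end{proof}

\subsection{Proof of Theorem \ref{main3}}
By Lemma \ref{blocks}, the vector $x^{\alpha-1}\mathbf b(n,j)$ is admissible, and its moments span $I(E(n,j))$. For one orientation of the loop, its eigenvalues at $\infty$ are $e^{2\pi i\alpha}$ times $N$-th roots of unity, so none of them equals $1$. Lemma \ref{series} and \eqref{rank} give
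\begin{equation}\label{upper}
\dim_KI(E(n,j))\ll\ell^n(j+1)^3.
\end{equation}
By \eqref{IM}, each generator of $\mathcal W_n$ lies in $(\pi i)^\nu I(E(n,2(k-2)n))$ for an integer $\nu$ with $|\nu|\ll n$. This proves the upper bound.

For the lower bound, let $j:=(k-2)n$ and set
$$
y:=x^{\frac{\alpha}2}\,x(1-x)\,\mathbf b(n,j),\qquad h:=x^{\alpha-1}\mathbf b(2n,2j).
$$
The vector $y$ is admissible and bounded, and it has $m\ge\ell^n$ entries, which are linearly independent over $\C(x)$. The products of two of them are $K[x]$-linear combinations of entries of $h$.

We check the conditions of Theorem \ref{crit}. By Lemma \ref{blocks}, condition (1) holds with $D=(n+1)(j+1)\ll n^2$. A product of two eigenvalues at $\infty$ is $e^{2\pi i\alpha}$ times an $N$-th root of unity, which gives (2). By Lemmas \ref{denom} and \ref{blocks}, condition (3) holds with $t\ll n^2$. Therefore
$$
\dim_KI(E(2n,2j))\ge\dim_KW\left(yy^T\right)\gg\ell^{\frac n2}n^{-3}.
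$$
By Lemma \ref{reduce}, the space $I(E(2n,2j))$ lies in the sum of $O(n)$ spaces $(\pi i)^\nu\mathcal W_{2n}$. Hence $\dim_K\mathcal W_{2n}\gg\ell^{n/2}n^{-4}$. Since the spaces $\mathcal W_n$ increase with $n$, the proof is complete.\qed

\begin{remarks}\hspace{0cm}{\rm
\begin{enumerate}[leftmargin=*,label=\rm(\arabic*)]
\item By \eqref{upper}, the generators of $\mathcal W_n$ with $r\le r_0$ span a space of dimension $O(\ell^{r_0}n^4)$. The exponential growth is thus caused by the depth, and not by the freedom in the choice of $F$.
\item For $\frac ab\in\Q$, the functions $f_j(\tau+\frac ab)$ are again cusp forms for a subgroup of finite index, with coefficients in a number field. So Theorem \ref{main3} also applies to integrals starting at any fixed cusp $\frac ab$, that is, to the additive twists considered in \cite{BD}.
\item We do not assume that $\G$ is a congruence subgroup. By Belyi's theorem, the case $k=2$ covers the holomorphic differentials on every curve of genus at least $2$ over $\overline\Q$, with $\ell$ equal to the genus.
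\end{enumerate}}
\end{remarks}

\end{document}
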